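\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumitem}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

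\begin{document}
\title{Elkies's conjecture and effective Mordell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and let $X_0(N)^*$ be the quotient of $X_0(N)$ by all Atkin--Lehner involutions. Elkies conjectured that for large $N$ every $K$-point of $X_0(N)^*$ is a cusp or a CM point. We prove that, for large $N$, any other $K$-point produces a point of the Fermat quartic whose height exceeds the logarithmic discriminant of its field of definition by a factor $N^c$. Consequently, a height bound for this one curve that is polynomial in the degree and linear in the logarithmic discriminant implies Elkies's conjecture in full, including the levels with many prime factors. The key step is a power-saving bound for the primes at which a point of $X_0(n)$ meets a Heegner divisor.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a number field of discriminant $D_K$. Let $N$ be a positive integer with $\omega(N)$ prime factors, and let $X_0(N)^*$ be the quotient of $X_0(N)$ by its Atkin--Lehner group, which has order $2^{\omega(N)}$. The non-cuspidal points of $X_0(N)^*(K)$ give \defi{$K$-curves}, that is, elliptic curves over $\Qbar$ isogenous to all of their conjugates over $K$. A point is \defi{exceptional} if it is neither a cusp nor a CM point. Elkies \cite{Elkies} conjectured that $X_0(N)^*(K)$ has no exceptional points once $N$ is large in terms of $K$.

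This conjecture is a principal motivation for quadratic Chabauty on modular curves. The Jacobian of $X_0(N)^*$ is not expected to have a quotient of rank zero, so Mazur's method is unavailable. Quadratic Chabauty \cite{BD,DLF} takes its place, and Hashimoto \cite{Hashimoto} showed how to obtain its equations from two $p$-adic Gross--Zagier formulas. These methods handle one level at a time; see \cite{ADK,AHS} for recent work. Over $\Q$, there are uniform results for proper prime powers \cite{BPR} and an integrality theorem for non-squarefree levels \cite{HKLF}. Both use the presence of several cusps, whereas $X_0(N)^*$ has only one cusp when $N$ is squarefree.

Proofs of the conjectures of Vojta and Bombieri--Lang were recently announced by Alp\"oge and a collaborator and by OpenAI; we rely on the accounts in \cite{Asiryan,Mello,Turcas}. \c{T}urca\c{s} \cite{Turcas} deduces from Bombieri--Lang that cyclic isogenies of non-CM elliptic curves over fields of degree $d$ have degree bounded in terms of $d$. He also reports an announced bound $Cd^4$ for isogenies of prime degree. These statements do not give Elkies's conjecture. A $K$-point of $X_0(N)^*$ lifts to $X_0(N)$ only over a field of degree up to $2^{\omega(N)}[K:\Q]$. The first result therefore needs $\omega(N)$ to be bounded, and the second says nothing when $N$ is the product of the first $\omega(N)$ primes.

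Our main theorem, Theorem~\ref{thm:main}, is unconditional and covers all levels. Suppose $N$ is large and $y^2=x(x-1)(x-\lambda)$ lies above an exceptional point of $X_0(N)^*(K)$. Put $L=K(\lambda^{1/4},(1-\lambda)^{1/4})$. We prove that
\[
[L:K]\le 96\cdot 2^{\omega(N)}\qquad\text{and}\qquad h(\lambda)\ge N^{c}\,(1+\log|D_L|),
\]
where $c>0$ is an absolute constant. Since $2^{\omega(N)}=N^{o(1)}$, this is incompatible with any bound
\begin{equation}\label{eqn:mordell}
h(x)\le (2[L:\Q])^{A}\,(1+\log|D_L|)\qquad\text{for all $L$ and all $x,y\in L$ with $x^4+y^4=1$.}
\end{equation}
Hence \eqref{eqn:mordell}, for any constant $A$, implies Elkies's conjecture over every number field, in the effective form $N\le(2+\log|D_K|)^{B}$ (Theorem~\ref{thm:elkies}).

We do not prove \eqref{eqn:mordell}, so we fall short of an unconditional proof of the conjecture. The announced effective Mordell bound for plane curves is, over $\Q$, polynomial in the degree of the curve and linear in its height \cite[Assumption~1]{Asiryan}. We have not seen how it depends on the ground field, and so we keep \eqref{eqn:mordell} as a hypothesis. None of our proofs uses an announced result.

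The difficulty is to bound $D_L$. Apart from a small set of primes, $L$ ramifies only where our point meets certain Heegner divisors, such as the fixed points of Atkin--Lehner involutions. Theorem~\ref{thm:heegner} bounds these intersections. We regard a pair of isogenous curves as a point on the modular diagonal quotient surface \cite{KS} of an auxiliary prime level $M$. This requires no field extension. At the primes in question, the point reduces to a divisor that accounts for only about $1/M$ of the preimage of the diagonal. So there are functions of bounded weight that vanish to high order on this divisor, and the product formula applies. If the function vanishes at our point, we repeat the construction on its zero locus with a second auxiliary prime.

The construction is a form of Runge's method in dimension two \cite{Levin}. Bilu and Parent introduced the combination of Runge's method with isogeny estimates; see \cite{BPR}. Bakker and Tsimerman \cite{BT} proved geometric multiplicity bounds at CM points on the same surfaces. Bounding level structures by height conjectures goes back to Frey \cite{Frey}; see also \cite{AVA}. The passage from Mordell to $abc$ through a ramified cover is due to Moret-Bailly \cite{MB}.

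Section~\ref{sec:background} fixes notation and recalls the results we quote. Section~\ref{sec:aux} constructs the auxiliary functions, and Section~\ref{sec:heegner} applies them to Heegner divisors. Section~\ref{sec:points} treats $X_0(N)^*$.

\section{Background and notation}\label{sec:background}

\subsection{Heights and sizes}
Let $h$ be the absolute logarithmic Weil height. The constants implied by $\ll$ and $O(1)$ are absolute and effective, and ``large'' means larger than such a constant. For a set $S$ of primes we write
\[
\theta(S)=\sum_{\ell\in S}\log\ell .
\]
The number of divisors of $n$ is $\tau(n)$, so that $2^{\omega(n)}\le\tau(n)=n^{o(1)}$.

The \defi{size} of a nonzero integer polynomial $G$ in at most three variables is $2+\deg G+\log\|G\|_1$, where $\|G\|_1$ is the sum of the absolute values of the coefficients.

\begin{lemma}\label{lem:size}
Let $T\ge2$.
\begin{enumerate}
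\item Factors and nonzero resultants of polynomials of size at most $T$ have size $T^{O(1)}$.
\item If $G(u,v)$ has size at most $T$, $h(z)\le T$, and $G(z,v)$ is not the zero polynomial, then its roots have height $T^{O(1)}$.
\item Let $r\le T$, and let $U\subseteq\Qbar^{r}$ be a Galois-stable subspace defined by linear equations whose coefficients have height at most $T$. Then $U$ is spanned by integer vectors with entries bounded by $\exp(T^{O(1)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two parts follow from Gelfond's inequality, the Sylvester determinant, and the usual bound for the roots of a polynomial \cite[Section~1.6]{BG}. For the third, the reduced echelon form of the equations depends only on $U$, so its entries are rational. They are quotients of minors of order at most $r$, so they have height $T^{O(1)}$. Read off a basis of $U$ and clear denominators.
\end{proof}

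\subsection{Legendre curves and isogenies}\label{sec:legendre}
Let $E_u$ be the curve $y^2=x(x-1)(x-u)$, with invariant $j(u)=256(u^2-u+1)^3/(u^2(u-1)^2)$. Order its points of order two as $(0,0),(1,0),(u,0)$. Over an algebraically closed field of characteristic not $2$, an elliptic curve with such an ordering is isomorphic to a unique $E_u$, by an isomorphism that is unique up to sign. For every odd prime $M$, the geometric monodromy group of $E_u[M]$ in characteristic zero is $\SL_2(\F_M)$.

Let $w$ be a valuation of $\Qbar$ above an odd prime. Then $j(\lambda)$ is integral at $w$ if and only if $\lambda$ and $1-\lambda$ are units at $w$. In this case we call $\lambda$ \defi{good at $w$}. This property is invariant under isogeny. A bar denotes reduction at $w$, which preserves degrees of isogenies.

We use the isogeny estimate of Masser and W\"ustholz, in the form given by Gaudron and R\'emond. Here $h_{\mathrm{Fal}}$ is the stable Faltings height.

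\begin{theorem}[{\cite[Th\'eor\`eme~1.4]{GR}}]\label{thm:isogeny}
Let $A$ and $A'$ be abelian varieties of dimension at most $2$ that are isogenous over a number field $F$. Then there are $F$-isogenies $A\to A'$ and $A'\to A$ of degree at most $(2[F:\Q]\max(1,h_{\mathrm{Fal}}(A)))^{O(1)}$.
\end{theorem}

Suppose $E_\lambda$ has no CM and $\psi\colon E_\lambda\to E_\mu$ is a cyclic isogeny of degree $n$ over $\Qbar$. Then $\Hom(E_\lambda,E_\mu)=\Z\psi$. Thus $n$ divides the degree of every isogeny between the two curves, and $\psi$ is defined up to sign over $\Q(\lambda,\mu)$. Theorem~\ref{thm:isogeny} gives an absolute constant $\kappa\ge1$ with
\begin{equation}\label{eqn:isog}
n\le\bigl([\Q(\lambda,\mu):\Q]\,(2+\min(h(\lambda),h(\mu)))\bigr)^{\kappa}.
\end{equation}
The quantities $1+h(\lambda)$, $1+h(j(\lambda))$, and $\max(1,h_{\mathrm{Fal}}(E_\lambda))$ have bounded ratios \cite{Silverman}. An isogeny of degree $n$ changes $h_{\mathrm{Fal}}$ by at most $\frac12\log n$ \cite{Faltings}. Hence
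\begin{equation}\label{eqn:faltings}
h(\mu)\ll 1+h(\lambda)+\log n .
\end{equation}

\subsection{Modular forms of auxiliary level}
Let $M\ge5$ be prime. Let $Y=\mathbf P^1-\{0,1,\infty\}$ over $\Z[1/2M]$, with coordinate $u$. Let $\calB\to Y$ be the finite \'etale cover classifying isomorphisms $b\colon\F_M^2\to E_u[M]$. The Weil pairing of the basis $b$ is a function $\zeta$ on $\calB$.

For $a,a'\in\F_M^2$ with $a$, $a'$, $a+a'$ nonzero, let $s_{a,a'}$ be the slope of the line through $b(a)$ and $b(a')$, the tangent being used if $a=a'$. We call these functions \defi{slopes}. Evaluated against the differential $dx/2y$, they are weight one Eisenstein series on $\Gamma(M)$, and they span all such series. Khuri-Makdisi \cite{KM} proved that the ring they generate over $\C$ contains every modular form on $\Gamma(M)$ of weight at least $2$.

Let $\calF$ be the set of functions $\zeta^i\,(Ms_1)\cdots(Ms_{14})$, where $0\le i<M$ and $s_1,\dots,s_{14}$ are slopes. It has $M^{O(1)}$ elements. Each is \defi{even}, meaning invariant under $b\mapsto-b$.

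\begin{lemma}\label{lem:forms}
\hfill
\begin{enumerate}
\item Every $f\in\calF$ is integral over $\Z[u]$. It satisfies $|f|\le\max(1,|u|)^7$ for non-archimedean absolute values, and $|f|\le\exp(M^{O(1)})\max(1,|u|)^7$ on $\calB(\C)$.
\item If $z\in Y(\Qbar)$ and $j(z)\ne0,1728$, then $\calF$ spans the even functions on the fiber of $\calB$ over $z$.
\item If $z\in Y(\Qbar)$ and $f\in\calF$, then the values of $d^rf/du^r$ over $z$ have height $(M+r+h(z))^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $M$th division polynomial lies in $\Z[u,x]$. It has total degree $(M^2-1)/2$ and leading term $Mx^{(M^2-1)/2}$, and its defining recursion shows that its size is $M^{O(1)}$. Let $x$ be one of its roots. Then $Mx$ is integral over $\Z[u]$, and $|Mx|\le\max(1,|u|)$, up to a factor $\exp(M^{O(1)})$ in the archimedean case. A line of slope $s$ meeting $E_u$ at points with abscissas $x_1,x_2,x_3$ satisfies $s^2=x_1+x_2+x_3-1-u$. The claims follow.

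(2) The powers of $\zeta$ separate the geometric components of $\calB$, so we may fix the Weil pairing. The bases up to sign then form a reduced fiber $D$ of $X(M)\to X(1)$. Let $\underline\omega$ be the Hodge bundle. Since $D$ is the divisor of a form of weight $12$, we have $\underline\omega^{14}(-D)\simeq\underline\omega^2\simeq\Omega^1(\text{cusps})$, which has no $H^1$. So the forms of weight $14$ surject onto the functions on $D$. By Khuri-Makdisi's theorem, they are spanned by products of $14$ slopes.

(3) Work on a connected component of $\calB_\Q$. By (1), the characteristic polynomial of $f$ over $\Z[u]$ has size $M^{O(1)}$, and therefore so does its minimal polynomial $G(u,X)$. Implicit differentiation gives $d^rf/du^r=A_r(u,f)/G_X(u,f)^{2r}$, where $A_r$ is zero or has size $(M+r)^{O(1)}$. Eliminate $X$ between $G$ and $G_X^{2r}X'-A_r$, and factor the resultant. We find that $d^rf/du^r$ is a root of an irreducible polynomial in $\Z[u,X']$ of size $(M+r)^{O(1)}$ and positive degree in $X'$. Being irreducible, it does not vanish identically at $u=z$. Apply Lemma~\ref{lem:size}(2).
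\end{proof}

\section{Auxiliary functions on a modular surface}\label{sec:aux}

In this section we construct functions on a modular surface of level $M$ that vanish to high order along a Heegner divisor. Their weight does not grow with $M$. Section~\ref{sec:construct} gives the construction. Section~\ref{sec:monodromy} shows that the surface remains irreducible over non-modular curves, which will let us use the construction twice.

\begin{assumption}
We fix integers $n\ge1$ and $t$, and a prime $M\ge5$ not dividing $n$.
\end{assumption}

Let $u,v$ be the coordinates on $Y\times Y$. Let $Z_M\to Y\times Y$ classify the isomorphisms $\gamma\colon E_u[M]\to E_v[M]$ that raise the Weil pairing to the $n$th power. This is a finite \'etale cover of degree $M(M^2-1)$. It is connected over $\C$, because the monodromy group $\SL_2(\F_M)^2$ acts transitively on a fiber. Over the diagonal $u=v$, the map $\gamma$ is an automorphism of determinant $n$. Let $\Theta$ be the open and closed part of $Z_M|_{u=v}$ on which $\gamma$ has trace $t$. Counting matrices with given trace and determinant shows that $\Theta$ has degree at most $M(M+1)$ over the diagonal.

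\subsection{Construction}\label{sec:construct}
For $f,g\in\calF$, define a regular function on $Z_M$ by
\[
[f,g](u,v,\gamma)=\sum_b f(u,b)\,g(v,\gamma b),
\]
where $b$ runs over the fiber of $\calB$ over $u$. It is invariant under $\gamma\mapsto-\gamma$.

\begin{definition}
A \defi{form of level $M$ and height at most $\eta$} is a function $\Phi=\sum_{f,g\in\calF}c_{f,g}[f,g]$, where the $c_{f,g}$ are integers of absolute value at most $e^{\eta}$.
\end{definition}

If $x\in Z_M(\Qbar)$ lies over $(\lambda,\mu)$, then Lemma~\ref{lem:forms}(1) gives
\begin{equation}\label{eqn:value}
h(\Phi(x))\le 7h(\lambda)+7h(\mu)+\eta+M^{O(1)}.
\end{equation}
Let $\Nm\Phi$ be the product of $\Phi$ along the fibers of $Z_M\to Y\times Y$. It is a rational function integral over $\Z[u,v]$, so it lies in $\Z[u,v]$. By the archimedean bound in the same lemma and Cauchy's inequality, it is zero or has size $(M+\eta)^{O(1)}$.

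Orders of vanishing on $Z_M(\Qbar)$ are taken in the local coordinates $u,v$.

\begin{proposition}\label{prop:aux}
Let $\calR\subset Y(\Qbar)$ be a finite Galois-stable set of numbers of height at most $\eta$. Let $C$ be a positive integer with $5C^2\max(1,\#\calR)\le M$. Let $u_0,v_0\in Y(\Qbar)$ have $j$-invariants different from $0$ and $1728$. Then there is a form $\Phi$ of height $(M+\eta)^{O(1)}$ such that
\begin{enumerate}
\item $\Phi$ vanishes to order at least $C$ at every point of $\Theta$ over $(z,z)$, for every $z\in\calR$;
\item $\Phi$ is not identically zero on the fiber over $(u_0,v_0)$.
\end{enumerate}
If $\#\calR\ge C+14$, then $\Phi$ vanishes to order at least $C$ at every point of $\Theta(\Qbar)$.
\end{proposition}
\begin{proof}
Let $U\subseteq\Qbar^{\calF\times\calF}$ be the space of coefficient vectors satisfying (1). It is Galois-stable. Its codimension is at most
\[
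\#\calR\cdot M(M+1)\cdot C^2\le M^2(M+1)/5<M(M^2-1)/2 .
\]
We have $\partial_u^r\partial_v^{r'}[f,g]=[f^{(r)},g^{(r')}]$. So by Lemma~\ref{lem:forms}(3), the equations of $U$ have coefficients of height $(M+\eta)^{O(1)}$. By Lemma~\ref{lem:size}(3), $U$ is spanned by forms of height $(M+\eta)^{O(1)}$.

Let $\gamma$ lie over $(u_0,v_0)$, and choose a basis $b$ over $u_0$. By Lemma~\ref{lem:forms}(2), linear combinations of elements of $\calF$ give the indicator functions of $\{\pm b\}$ and $\{\pm\gamma b\}$. Their bracket is twice the indicator function of $\{\pm\gamma\}$. So evaluation on the fiber over $(u_0,v_0)$ has rank $M(M^2-1)/2$, and its kernel cannot contain $U$. One of the spanning forms therefore satisfies (2).

For the last assertion, put $\vartheta_u=u(1-u)\partial_u$ and $\vartheta_v=v(1-v)\partial_v$. By Lemma~\ref{lem:forms}(1), the Puiseux expansions of $f\in\calF$ have non-negative exponents at $u=0$ and $u=1$, and involve no power of $u$ above $u^7$ at infinity. Hence $\vartheta_u^rf$ is bounded near $0$ and $1$ and grows at most like $|u|^{7+r}$. For $r+r'<C$, consider
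\[
\bigl(\vartheta_u^r\vartheta_v^{r'}\Phi\bigr)\big|_{\Theta}\Big/\prod_{z\in\calR}(u-z).
\]
This function is holomorphic on $\Theta(\C)$ by (1), and it is bounded near the punctures over $0$ and $1$. It tends to zero over infinity, since $14+r+r'<\#\calR$. It is therefore zero on every component of $\Theta(\C)$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $w$ be a valuation of $\Qbar$ above a prime $\ell\nmid 2M$. Let $x\in Z_M(\Qbar)$ lie over $(\lambda,\mu)$, with $\lambda$ and $\mu$ good at $w$, and suppose that $x$ reduces to a point of $\Theta$. Let $z\in\Qbar$ be congruent to $\lambda$ at $w$. If a form $\Phi$ vanishes to order at least $C$ at the points of $\Theta$ over $(z,z)$, then
\[
w(\Phi(x))\ge C\min\bigl(w(\lambda-z),\,w(\mu-z)\bigr).
\]
\end{lemma}
\begin{proof}
Let $\calO$ be the ring of integers of a sufficiently large finite extension of $\Q_\ell$. Since $\Theta$ is \'etale over the diagonal, there is $x'\in\Theta(\calO)$ over $(z,z)$ with the same reduction as $x$. Since $Z_M$ is \'etale over $Y\times Y$, its completed local ring at this reduction is $\calO[[u-z,v-z]]$, with $x'$ at the origin. The expansion of $\Phi$ in this ring has no terms of degree less than $C$.
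\end{proof}

\subsection{Irreducibility over non-modular curves}\label{sec:monodromy}
Let $Y_r\subset (Y\times Y)_{\Qbar}$ be the curve of pairs $(u,v)$ such that $E_u$ and $E_v$ are related by a cyclic isogeny of degree $r$. It has degree $O(r^2)$.

\begin{proposition}\label{prop:irred}
There is an absolute constant $\kappa_1>1$ with the following property. Let $G\in\Z[u,v]$ be irreducible of size at most $T$. Let $V$ be the smooth locus of a geometric component of the curve $G=0$ in $(Y\times Y)_{\Qbar}$. Assume that $u$ and $v$ are non-constant on $V$, and that $V$ lies in no $Y_r$. If $M\ge T^{\kappa_1}$, then the preimage of $V$ in $Z_M$ is irreducible.
\end{proposition}
\begin{proof}
We first find a small point of $V$ at which the two curves are not isogenous. All but $T^{O(1)}$ of the integers $a$ with $3\le a\le X$ occur in a point $(a,a')\in V(\Qbar)$. The number $a'$ has degree at most $T$ and height $(T+\log X)^{O(1)}$. The curve $E_a$ has no CM, since $j(a)$ is non-integral at an odd prime dividing $a(a-1)$. If $E_a$ and $E_{a'}$ are isogenous, then \eqref{eqn:isog} puts $(a,a')$ on a curve $Y_r$ with $r\le(T+\log X)^{O(1)}$. By B\'ezout's theorem, $V$ has only $(T+\log X)^{O(1)}$ such points. Taking $X$ to be a large fixed power of $T$, we obtain a point $(a,a')\in V(\Qbar)$ of height $T^{O(1)}$ with $\Hom(E_a,E_{a'})=0$. Both $V$ and this point are defined over a number field $k$ of degree at most $T^2$.

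Let $H\subseteq\SL(E_a[M])\times\SL(E_{a'}[M])$ be the geometric monodromy group of $V$ at this point. It suffices to show that $H$ is the whole product. The functions $u$ and $v$ have degree at most $T$ on $V$, so each projection of $H$ has index at most $T<M$. A subgroup of index less than $M$ contains every element of order $M$, and these elements generate $\SL_2(\F_M)$. So both projections are surjective.

Suppose that $H$ is a proper subgroup. As $\SL_2(\F_M)$ is perfect, the image of $H$ in $\PSL_2(\F_M)^2$ is also proper. By Goursat's lemma, it is the graph of an isomorphism. Since $M$ is prime, this isomorphism is induced by a linear isomorphism $\iota\colon E_a[M]\to E_{a'}[M]$. The image of $\operatorname{Gal}(\Qbar/k)$ normalizes $H$, so $\iota$ intertwines the two Galois actions up to a character. Comparing determinants shows that the character has order at most $2$. Thus the graph $\Gamma$ of $\iota$ is defined over a field of degree at most $2T^2$.

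We finish as in \cite{MW}. Put $A=E_a\times E_{a'}$. By Theorem~\ref{thm:isogeny}, there is an isogeny $\beta\colon A/\Gamma\to A$ of degree $T^{O(1)}$. The composite $A\to A/\Gamma\to A$ is a diagonal endomorphism, because the factors are not isogenous. It kills $\Gamma$, so it kills all of $A[M]$. Hence $M^4$ divides $M^2\deg\beta$, and $M\le T^{O(1)}$. This is impossible if $\kappa_1$ is large enough.
\end{proof}

\section{Intersections with Heegner divisors}\label{sec:heegner}

In this section we bound the primes at which an isogeny between non-CM curves reduces to an endomorphism of prescribed trace.

\begin{assumption}\label{hyp:pair}
\hfill
\begin{enumerate}
\item Let $\lambda,\mu\in\Qbar-\{0,1\}$, and assume that $E_\lambda$ has no CM;
\item let $\psi\colon E_\lambda\to E_\mu$ be a cyclic isogeny of degree $n>1$;
\item let $F=\Q(\lambda,\mu)$ and $d=[F:\Q]$.
\end{enumerate}
\end{assumption}

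\begin{definition}
For $t\in\Z$, let $S(\psi,t)$ be the set of odd primes lying below a valuation $w$ of $\Qbar$ such that $\lambda$ is good at $w$, $\bar\lambda=\bar\mu$, and the endomorphism $\bar\psi$ of $\bar E_\lambda$ has trace $t$.
\end{definition}

At these primes, the point of $X_0(n)$ given by $\psi$ meets the Heegner divisor on which the $n$-isogeny is a root of $X^2-tX+n$. The trivial bound, which uses only the congruence $\bar\lambda=\bar\mu$, is $\theta(S(\psi,t))\le d\,h(\lambda-\mu)$.

\begin{theorem}\label{thm:heegner}
There is an absolute constant $c_1$, with $0<c_1\le1/\kappa$, such that the following holds. If $n$ is large and $d\le n^{c_1}$, then for every $t\in\Z$,
\[
\theta(S(\psi,t))\le n^{-c_1}h(\lambda).
\]
\end{theorem}
\begin{proof}
Write $S=S(\psi,t)$. Let $0<\epsilon\le1/(4\kappa)$, and put $T=\lceil n^\epsilon\rceil$ and $c_1=\epsilon/3$. Finitely many bounds of the form $T^{O(1)}$ occur below, with exponents independent of $\epsilon$. We fix $\epsilon$ so small that each of them is at most $n^{1/(4\kappa)}$ for large $n$. By \eqref{eqn:isog} and \eqref{eqn:faltings},
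\begin{equation}\label{eqn:large}
\min(h(\lambda),h(\mu))\ge n^{1/(2\kappa)}\qquad\text{and}\qquad h(\mu)\ll h(\lambda).
\end{equation}
For large $n$ we have $\log n\le T$. So for every $X\ge T$, Chebyshev's estimates give a prime $M\nmid n$ with $X\le M\ll X$.

For such a prime $M$, the restriction of $\psi$ to $E_\lambda[M]$ defines a point $x_M\in Z_M(\Qbar)$ over $(\lambda,\mu)$. Since $\psi$ is defined up to sign over $F$, every form $\Phi$ of level $M$ satisfies $\Phi(x_M)\in F$. For each $\ell\in S$, choose a valuation $w_\ell$ as in the definition of $S$, normalized so that $w_\ell(F^\times)=\Z$. Then $w_\ell(\lambda-\mu)\ge1$. If $\ell\ne M$, then $x_M$ reduces at $w_\ell$ to a point of $\Theta$.

It is enough to find a form $\Phi$, of level and height $T^{O(1)}$, and a set $S_0$ with $\theta(S_0)\le T^{O(1)}$, such that
\begin{equation}\label{eqn:goal}
\Phi(x_M)\ne0\qquad\text{and}\qquad w_\ell(\Phi(x_M))\ge T\quad\text{for all }\ell\in S-S_0 .
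\end{equation}
Indeed, the product formula, \eqref{eqn:value}, and \eqref{eqn:large} then give
\[
T\,\theta(S-S_0)\le d\,h(\Phi(x_M))\ll d\,h(\lambda).
\]
Therefore $\theta(S)\ll n^{-2\epsilon/3}h(\lambda)+n^{1/(4\kappa)}\ll n^{-2\epsilon/3}h(\lambda)$, which proves the theorem for large $n$.

\medskip
\emph{The first auxiliary level.}
Choose a prime $M_1\nmid n$ with $5T^2(T+14)\le M_1\le T^{O(1)}$. Apply Proposition~\ref{prop:aux} with $C=T$, $\calR=\{2,3,\dots,T+15\}$, and $u_0=v_0=3$. We obtain a nonzero form $\Phi_1$ of height $T^{O(1)}$ that vanishes to order at least $T$ along all of $\Theta$. Lemma~\ref{lem:local} with $z=\lambda$ gives $w_\ell(\Phi_1(x_{M_1}))\ge T$ for $\ell\in S-\{M_1\}$. If $\Phi_1(x_{M_1})\ne0$, then \eqref{eqn:goal} holds.

\medskip
\emph{The zero locus.}
Suppose instead that $\Phi_1(x_{M_1})=0$. Since $Z_{M_1}$ is irreducible over $\C$, the polynomial $\Nm\Phi_1$ is nonzero. It has an irreducible factor $G\in\Z[u,v]$, of size $T^{O(1)}$, with $G(\lambda,\mu)=0$. Put $\delta=\deg G$. Choose a geometric component of $G=0$ through $(\lambda,\mu)$, and let $V$ be its smooth locus in $(Y\times Y)_{\Qbar}$.

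If $u$ or $v$ were constant on $V$, then $G$ would be a polynomial in that variable alone. Then $\lambda$ or $\mu$ would have height $T^{O(1)}$, contrary to \eqref{eqn:large}. Suppose that $V\subseteq Y_r$. Then $r=n$, because $E_\lambda$ has no CM. So $V$ dominates $X_0(n)$, on which $j$ has degree at least $n$. But $j(u)$ has degree at most $6\delta<n$ on $V$, a contradiction.

Thus Proposition~\ref{prop:irred} applies to $V$. Moreover $G\ne\pm(u-v)$, since the diagonal lies in $Y_1$. Hence $G_0(u)=G(u,u)$ is a nonzero polynomial.

\medskip
\emph{The second auxiliary level.}
Let $\calR$ now be the set of roots of $G_0$ other than $0$ and $1$. It has at most $\delta$ elements, each of height $T^{O(1)}$. Put $C=\delta T$. Choose a prime $M_2\nmid n$ with $5\delta C^2\le M_2\le T^{O(1)}$, large enough that the preimage of $V$ in $Z_{M_2}$ is irreducible. Choose $(u_0,v_0)\in V(\Qbar)$ with $j$-invariants different from $0$ and $1728$. Let $\Phi_2$ be the form of height $T^{O(1)}$ given by Proposition~\ref{prop:aux}.

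The form $\Phi_2$ is not identically zero on the irreducible preimage of $V$. So $\Nm\Phi_2$ is not identically zero on $V$, and it is coprime to $G$. If $\Phi_2(x_{M_2})$ were zero, then $\lambda$ would be a root of the nonzero resultant of $G$ and $\Nm\Phi_2$ with respect to $v$. This would give $h(\lambda)\le T^{O(1)}$, contrary to \eqref{eqn:large}. Hence $\Phi_2(x_{M_2})\ne0$.

Let $S_0$ consist of $M_2$ and the primes dividing the leading coefficient of $G_0$. Let $\ell\in S-S_0$. Then
\[
w_\ell(G_0(\lambda))=w_\ell\bigl(G(\lambda,\lambda)-G(\lambda,\mu)\bigr)\ge w_\ell(\lambda-\mu)\ge1 .
\]
So $G_0$ has a root $z$ with $w_\ell(\lambda-z)\ge1/\delta$, and then also $w_\ell(\mu-z)\ge1/\delta$. Since $\lambda$ is good at $w_\ell$, we have $z\ne0,1$, and so $z\in\calR$. Lemma~\ref{lem:local} gives $w_\ell(\Phi_2(x_{M_2}))\ge C/\delta=T$. This proves \eqref{eqn:goal}.
\end{proof}

\section{Rational points on Atkin--Lehner quotients}\label{sec:points}

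We now turn to $X_0(N)^*$. Section~\ref{sec:bad} bounds the primes of bad reduction of an exceptional point. Section~\ref{sec:ram} shows that the remaining ramified primes belong to a few of the sets $S(\psi,t)$. The main theorem and its consequences are in Section~\ref{sec:main}.

\begin{assumption}\label{hyp:point}
\hfill
\begin{enumerate}
\item Let $(E,\mathcal C)\in X_0(N)(\Qbar)$ lie above an exceptional point of $X_0(N)^*(K)$;
\item write $E=E_\lambda$ and $E/\mathcal C=E_{\lambda'}$, and let $\phi\colon E_\lambda\to E_{\lambda'}$ have kernel $\mathcal C$;
\item put $F=K(\lambda,\lambda')$ and $d=[F:\Q]$;
\item put $\epsilon=c_1/100$ and $c=\epsilon c_1/100$, with $c_1$ as in Theorem~\ref{thm:heegner};
\item assume that $N$ is large and that $\log|D_K|\le N^c$.
\end{enumerate}
\end{assumption}

For $m\mid N$ with $\gcd(m,N/m)=1$, the Atkin--Lehner involution $W_m$ sends $(E,\mathcal C)$ to $(E/\mathcal C[m],(\mathcal C+E[m])/\mathcal C[m])$. Every conjugate of $(E,\mathcal C)$ over $K$ has this form. Hence $[K(\lambda):K]\le6\cdot2^{\omega(N)}$ and $[F:K]\le36\cdot2^{\omega(N)}$. Minkowski's bound gives $[K:\Q]\ll1+\log|D_K|$. Together with \eqref{eqn:isog}, this yields
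\begin{equation}\label{eqn:dh}
d\le N^{2c}\qquad\text{and}\qquad h(\lambda)\ge N^{1/(2\kappa)}\ge N^{50\epsilon}.
\end{equation}

\subsection{Primes of bad reduction}\label{sec:bad}
\begin{lemma}\label{lem:bad}
Let $S_{\mathrm{bad}}$ be the set of primes lying below a valuation at which $j(\lambda)$ is not integral. Then $\theta(S_{\mathrm{bad}})\le N^{-1/3}h(\lambda)$.
\end{lemma}
\begin{proof}
For $a\mid N$, let $j_a$ be the invariant of $E/\mathcal C[a]$. It lies in $F$, because $\phi$ is defined up to sign over $F$. By \eqref{eqn:faltings} and \eqref{eqn:dh}, we have $h(j_a)\ll h(\lambda)$.

Suppose that $w(j(\lambda))<0$, where $w(F^\times)=\Z$. Write $E$ as a Tate curve with parameter $q$. Let $a$ be the number of roots of unity in $\mathcal C$, and let $N=ab$. Then $E/\mathcal C[a]$ has parameter $q^a$. The image of $\mathcal C$ in this curve has order $b$ and contains no root of unity other than $1$. It is therefore generated by a $b$th root of $q^a$, which is the parameter of $E_{\lambda'}$. Thus
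\[
w(j_a)=a\,w(j(\lambda))=b\,w(j(\lambda')),
\]
and so $-w(j_a)\ge\max(a,b)\ge\sqrt N$. Summing over the primes gives
\[
\sqrt N\,\theta(S_{\mathrm{bad}})\le d\sum_{a\mid N}h(j_a)\ll d\,\tau(N)\,h(\lambda).\qedhere
\]
\end{proof}

\subsection{Ramified primes}\label{sec:ram}
\begin{lemma}\label{lem:inertia}
Let $\ell\notin S_{\mathrm{bad}}$ be a prime that ramifies in $K(\lambda)$ and does not divide $2ND_K$. Then there are a valuation $w$ above $\ell$, a conjugate $\mu$ of $\lambda$ with $\bar\mu=\bar\lambda$, and a cyclic isogeny $\psi\colon E_\lambda\to E_\mu$ of degree $m\mid N$, such that $\alpha=\bar\psi$ has the following properties.
\begin{enumerate}
\item The endomorphism $\alpha$ is not an integer.
\item We have $\bar\phi\alpha=\alpha'\bar\phi$ for some $\alpha'\in\End(\bar E_{\lambda'})$.
\item If $m\ge5$, then $\alpha$ has trace zero.
\end{enumerate}
\end{lemma}
\begin{proof}
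Choose $w$ and an element $\sigma$ of its inertia group with $\mu=\sigma\lambda\ne\lambda$. Since $\ell\nmid D_K$, the element $\sigma$ fixes $K$. So $\sigma(E,\mathcal C)=W_m(E,\mathcal C)$ for some $m$. This means that there is an isogeny $\psi\colon E_\lambda\to E_\mu$ with
\[
\ker\psi=\mathcal C[m]\qquad\text{and}\qquad\psi(\mathcal C+E[m])=\sigma\mathcal C .
\]
Applying $\sigma$ does not change the reductions of $\lambda$, $\lambda'$, $\phi$, or $\mathcal C$.

If $m>1$, then $\alpha$ is separable with nontrivial cyclic kernel, so it is not an integer. If $m=1$ and $\alpha=\pm1$, then $\psi$ is an isomorphism preserving the ordering of the points of order two. This forces $\mu=\lambda$, a contradiction. So (1) holds.

The kernel of $(\sigma\phi)\circ\psi$ contains $\mathcal C$. Hence $(\sigma\phi)\circ\psi=\psi'\circ\phi$ for an isogeny $\psi'\colon E_{\lambda'}\to E_{\sigma\lambda'}$. Reducing this identity gives (2).

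Finally, $\alpha(\bar E[m])=\bar{\mathcal C}[m]=\ker\alpha$, so $\alpha^2$ kills $\bar E[m]$. Let $t$ be the trace of $\alpha$. Then $t\alpha=\alpha^2+m$ kills $\bar E[m]$ as well. Since $\alpha(\bar E[m])$ is cyclic of order $m$, it follows that $m\mid t$. The inequality $t^2\le4m$ now gives (3).
\end{proof}

When $m$ is large, Theorem~\ref{thm:heegner} applies to $\psi$. When $m$ is small, we instead complete $\bar\phi$ to an endomorphism by means of an isogeny of small degree.

\begin{lemma}\label{lem:small}
Let $\varphi\colon A\to A'$ be an isogeny of elliptic curves over $\overline\F_\ell$, of degree prime to $\ell$. Let $\alpha\in\End(A)-\Z$ have degree $m$, and suppose that $\varphi\alpha=\alpha'\varphi$ with $\alpha'\in\End(A')$. Then there is an isogeny $\chi\colon A'\to A$ of degree at most $32m^3$ with $\chi\varphi\in\Q(\alpha)$.
\end{lemma}
\begin{proof}
Let $\Lambda=\{\chi\in\Hom(A',A):\chi\alpha'=\alpha\chi\}$. The centralizer of $\alpha$ in $\End(A)\otimes\Q$ is the imaginary quadratic field $\Q(\alpha)$. So $\chi\mapsto\chi\varphi$ identifies $\Lambda$ with a lattice in this field that is stable under $\Z[\alpha]$, and the degree form becomes a multiple of the norm form. The degree form is therefore $g$ times a primitive binary form whose discriminant is that of the multiplier ring of $\Lambda$. Here $g$ is the greatest common divisor of the degrees of the elements of $\Lambda$. The discriminant has absolute value at most $4m$, so the primitive form represents a positive integer that is at most $2m$.

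Let $\calO$ be the maximal order of $\Q(\alpha)$, and let $f=[\calO:\Z[\alpha]]$, so that $f^2\le4m$. It remains to show that $g\mid f^4$. The dual of $\varphi$ lies in $\Lambda$, so $\ell\nmid g$.

For a prime $q\ne\ell$, let $T$ and $T'$ be the $q$-adic Tate modules of $A$ and $A'$. The module $\Lambda\otimes\Z_q$ is saturated in $\Hom(T',T)$. Comparing ranks, it consists of all maps intertwining $\alpha'$ and $\alpha$. Both $\calO T$ and $\calO T'$ are free of rank one over $\calO\otimes\Z_q$. We thus obtain an intertwining map
\[
T'\subseteq\calO T'\simeq f\calO T\subseteq T,
\]
in which each inclusion has index dividing $f^2$. So the $q$-part of $g$ divides $f^4$.
\end{proof}

\begin{proposition}\label{prop:ram}
Let $S$ consist of $2$, the primes in $S_{\mathrm{bad}}$, and the primes that ramify in $K(\lambda)$. Then $\theta(S)\le N^{-50c}h(\lambda)$.
\end{proposition}
\begin{proof}
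Put $R=32N^{3\epsilon}$. The primes that divide $2ND_K$ or are at most $R$ contribute at most $N^{4\epsilon}$ to $\theta(S)$. By \eqref{eqn:dh}, this is at most $N^{-46\epsilon}h(\lambda)$. Lemma~\ref{lem:bad} bounds the contribution of $S_{\mathrm{bad}}$. To each remaining $\ell\in S$, attach the data of Lemma~\ref{lem:inertia}.

\medskip
\emph{Primes with $m>N^\epsilon$.}
Such a prime lies in $S(\psi,0)$. There are at most $d$ possible conjugates $\mu$. Each determines $\psi$ up to sign, and $S(-\psi,0)=S(\psi,0)$. We have $[\Q(\lambda,\mu):\Q]\le d^2\le N^{4c}$, while $m^{c_1}\ge N^{100c}$. By Theorem~\ref{thm:heegner}, these primes contribute at most
\[
d\,N^{-100c}h(\lambda)\le N^{-98c}h(\lambda).
\]

\medskip
\emph{Primes with $m\le N^\epsilon$.}
Let $\mathcal N$ be the set of $\nu$ such that $E_\nu$ is a quotient of $E_{\lambda'}$ by a subgroup of order at most $R$. There are at most $\sum_{r\le R}\sum_{a\mid r}a\le R^2$ such subgroups, so $\#\mathcal N\le6R^2$. The set $\mathcal N$ is stable under $\operatorname{Gal}(\Qbar/F)$. Hence
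\[
\#\mathcal N\le N^{7\epsilon}\qquad\text{and}\qquad[\Q(\lambda,\nu):\Q]\le6R^2d\le N^{7\epsilon}\quad\text{for }\nu\in\mathcal N .
\]
For each $\nu\in\mathcal N$, fix a generator $\psi_\nu$ of $\Hom(E_\lambda,E_\nu)$. It is cyclic, of some degree $n_\nu\le NR$. Composing it with an isogeny $E_\nu\to E_{\lambda'}$ of degree at most $R$ gives a multiple of $\phi$. So $n_\nu\ge N/R\ge\sqrt N$, and $n_\nu^{c_1}\ge N^{50\epsilon}$.

Now let $\ell$ be a prime with $m\le N^\epsilon$. Lemma~\ref{lem:small} gives an isogeny $\chi\colon\bar E_{\lambda'}\to\bar E_\lambda$ of degree at most $R<\ell$ with $\chi\bar\phi\in\Q(\alpha)$. Its kernel is the reduction of a subgroup of $E_{\lambda'}$ of the same order. The quotient by this subgroup has reduction identified with $\bar E_\lambda$ through $\chi$. Order its points of order two using this identification. By Section~\ref{sec:legendre}, we obtain $\nu\in\mathcal N$ with $\bar\nu=\bar\lambda$, and an isogeny $E_{\lambda'}\to E_\nu$ that reduces to $\pm\chi$.

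It follows that $\bar\psi_\nu$ is a rational multiple of $\chi\bar\phi$. So it is an algebraic integer of norm $n_\nu$ in $\Q(\alpha)$. The discriminant of $\Q(\alpha)$ has absolute value at most $4N^\epsilon$, and each imaginary quadratic field contains at most $6\tau(n_\nu)$ integers of norm $n_\nu$. The trace $t$ of $\bar\psi_\nu$ therefore belongs to a set that depends only on $\nu$ and has at most $24N^\epsilon\tau(n_\nu)\le N^{2\epsilon}$ elements.

Thus all these primes lie in a union of at most $N^{9\epsilon}$ sets $S(\psi_\nu,t)$. Theorem~\ref{thm:heegner} applies to each set, and the total contribution is at most $N^{-41\epsilon}h(\lambda)$. Since $\epsilon\ge100c$, adding the four contributions proves the proposition.
\end{proof}

\subsection{Elkies's conjecture}\label{sec:main}
We can now prove our main theorem.

\begin{theorem}\label{thm:main}
There are effective absolute constants $c>0$ and $N_0$ with the following property. Let $N\ge N_0$, and let $K$ be a number field with $\log|D_K|\le N^c$. Suppose that $(E_\lambda,\mathcal C)$ lies above an exceptional point of $X_0(N)^*(K)$. Choose $x,y\in\Qbar$ with $x^4=\lambda$ and $y^4=1-\lambda$, and put $L=K(x,y)$. Then
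\[
[L:K]\le96\cdot2^{\omega(N)}\qquad\text{and}\qquad h(\lambda)\ge N^c\,(1+\log|D_L|).
\]
\end{theorem}
\begin{proof}
The first bound holds because $[L:K(\lambda)]\le16$. Put $r=[L:\Q]$, so that $r\le16d\le N^{3c}$.

Let $S$ be as in Proposition~\ref{prop:ram}. A prime outside $S$ is odd and unramified in $K(\lambda)$, and $\lambda$ and $1-\lambda$ are units above it. It is therefore unramified in $L$. A prime of $L$ above $\ell$ with ramification index $e$ has different exponent at most $e-1+e\operatorname{ord}_\ell(e)$. So $\operatorname{ord}_\ell(D_L)\le r(1+\log_2r)\le r^2$. Since $\theta(S)\ge\log2$, we conclude that
\[
1+\log|D_L|\le3r^2\,\theta(S)\le3N^{-44c}h(\lambda)\le N^{-c}h(\lambda).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:elkies}
Assume that \eqref{eqn:mordell} holds for some $A\ge1$. Then there is a constant $B$, effectively computable from $A$, such that for every number field $K$ and every
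\[
N>(2+\log|D_K|)^B,
\]
the set $X_0(N)^*(K)$ consists of cusps and CM points.
\end{theorem}
\begin{proof}
Suppose that there is an exceptional point. If $B$ is large, then $N\ge N_0$ and $\log|D_K|\le N^c$, so Theorem~\ref{thm:main} applies. It gives a point $(x,y)$ on $x^4+y^4=1$ with $h(\lambda)=4h(x)$. Comparing with \eqref{eqn:mordell}, we find
\[
N^c\le4\bigl(192\cdot2^{\omega(N)}[K:\Q]\bigr)^A .
\]
Once $N$ exceeds an effective function of $A$, we have $2^{A\omega(N)}\le N^{c/2}$. Minkowski's bound then gives $N\le(2+\log|D_K|)^{O(A)}$. This is a contradiction if $B$ is large enough in terms of $A$.
\end{proof}

Elkies \cite{Elkies} proved that every $K$-curve without CM is isogenous to a curve lying above a point of $X_0(N)^*(K)$, for some squarefree $N$. Since $2^{\omega(N)}\le N$, we obtain the following.

\begin{corollary}
Assume \eqref{eqn:mordell}. Then every $K$-curve without CM is isogenous to an elliptic curve $E$ with $[K(j(E)):K]\le(2+\log|D_K|)^B$.
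\end{corollary}

\begin{remark}
The uniform $abc$ conjecture of Granville and Stark \cite{GS}, applied to $x^4+y^4=1$, predicts the much stronger bound $h(x)=O(1+\log|D_L|/[L:\Q])$. The power of $N$ in Theorem~\ref{thm:main} is what allows \eqref{eqn:mordell} to lose an arbitrary power of the degree. A bound with unspecified dependence on the degree, as in Vojta's inequality for points of bounded degree, gives by the same proof only the levels with $\omega(N)$ bounded.
\end{remark}

\end{document}
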